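\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sN}{\mathcal N}
\newcommand{\mfS}{\mathfrak S}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\OGW}{OGW}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
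\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Quadratically enriched counts of rational curves in projective spaces of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Grothendieck--Witt valued counts of rational curves through points of $\P^m$ for every $m\ge 2$, assuming that $m$ or the number of points is even. The ground field is arbitrary, and the points may have any separable residue fields. The space of stable maps is enlarged by components that parametrize trees of rational curves joined by lines through auxiliary points. We orient the evaluation map of the enlarged space over $\Z$, equivariantly for permutations of the points. For $m$ odd and real points, the signature of the count is, up to sign, one half of the open Gromov--Witten invariant of Solomon and Tukachinsky.
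\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X\to Y$ be a finite morphism between smooth varieties of equal dimension over a field $k$. A square root of $\omega_{X/Y}$, called an \emph{orientation}, turns the fiber over each $k$-point into a nondegenerate symmetric bilinear space. The class of this space in the Grothendieck--Witt ring $\GW(k)$ is a \emph{quadratically enriched count} of the fiber. Its rank is the ordinary count, and over $\R$ its signature is a signed count of real points.

Kass, Levine, Solomon and Wickelgren \cite{KLSWa} orient the evaluation map for rational curves on a del Pezzo surface, outside codimension two and under some hypotheses. This gives their quadratic Gromov--Witten invariants \cite{KLSWb}; see also \cite{Lev}. In higher dimension there is an obstacle that is already visible over $\R$. Welschinger's signed counts \cite{Wel1,Wel2} were defined in dimensions $2$ and $3$, and beyond these dimensions the contributions of nodal degenerations no longer cancel in pairs. Solomon and Tukachinsky \cite{ST1} overcame this in symplectic geometry by using bounding chains, which are differential forms on the real locus. This paper gives an algebraic solution for projective spaces, valid over all fields and in even as well as odd dimension.

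\begin{hyp}\label{hyp}
The integers $m\ge2$, $d\ge1$ and $n$ satisfy $(m+1)d+m-3=(m-1)n$, and at least one of $m$ and $n$ is even.
\end{hyp}

The equation says that one expects finitely many rational curves of degree $d$ through $n$ points of $\P^m$. The parity condition follows from it unless $m\equiv1\pmod4$. We assume Hypothesis~\ref{hyp} throughout and write $[n]=\{1,\dots,n\}$.

A \emph{splitting} is an unordered pair of \emph{sides} $(I,a)$ and $([n]\setminus I,d-a)$, where $\emptyset\ne I\ne[n]$ and $0\le a\le d$, and where a side of degree $0$ has at least two marks. It is \emph{odd} if
\[
|I|\equiv1\ (\mathrm{mod}\ 2)\quad\text{for $m$ odd},\qquad |I|+a\equiv1,2\ (\mathrm{mod}\ 4)\quad\text{for $m$ even}.
\]
This does not depend on the side chosen. Let $\Sigma$ be the set of odd splittings. Besides the points $p_1,\dots,p_n$, we choose an auxiliary point $o_\sigma\in\P^m$ for every $\sigma\in\Sigma$.

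A \emph{bridged curve} is a collection of stable rational curves of total degree $d$, indexed by the vertices of a tree, which together pass through $p_1,\dots,p_n$. Each edge must induce an odd splitting $\sigma$. The two curves at its ends need not meet. They are joined instead by a line through $o_\sigma$, which is not counted in the degree. The tree with one vertex gives the usual rational curves through $p_1,\dots,p_n$. See Definition~\ref{def:Z}.

Let $A$ be an \'etale $k$-algebra of degree $n$. The action of $\mfS_n$ on $\Sigma$ produces from $A$ an \'etale algebra $\Sigma_A$. The configurations $(p,o)$ of type $A$ form the variety
\[
Y_A=\Res_{A/k}\P^m\times\Res_{\Sigma_A/k}\P^m .
\]
In Section~\ref{sec:twist} we define a dense open $U_A\subset Y_A$ and an index $\operatorname{ind}(z)$ for each bridged curve $z$ through a configuration in $U_A$. For a reduced solution over $k$ the index is $\Tr_{k(z)/k}\la J_z\ra$, where $J_z$ is the Jacobian of the evaluation map.

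\begin{theorem}\label{thm:main}
Let $k$ be any field and $A$ an \'etale $k$-algebra of degree $n$. There is a unique $N_{m,d}(A)\in\GW(k)$ such that, for every field extension $K/k$ and every $y\in U_A(K)$,
\[
\sum_{z\text{ bridged curve through }y}\operatorname{ind}(z)=N_{m,d}(A)\otimes_kK\qquad\text{in }\GW(K).
\]
\end{theorem}

For $m\le3$ only ordinary curves occur in the sum. For $m\ge5$ and $d\ge2m+1$, curves with bridges do occur. See Lemma~\ref{lem:rank} and Remark~\ref{rem:occur}.

Let $R_{m,d}$ be the rank of $N_{m,d}(A)$. It does not depend on $A$, and Lemma~\ref{lem:rank} expresses it through Gromov--Witten invariants. Let $S_{m,d}$ be the signature of $N_{m,d}(\R^n)$. Let $G_{m,d}$ be the number of complex rational curves of degree $d$ through $n$ general points.

\begin{theorem}\label{thm:values}\
\begin{enumerate}
\item For every field $k$,
\[
N_{m,d}(k^n)=\frac{R_{m,d}+S_{m,d}}2\la1\ra+\frac{R_{m,d}-S_{m,d}}2\la-1\ra .
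\]
\item The integer $S_{m,d}$ is the expected value of the signed count of ordinary real rational curves through $n$ independent, uniformly distributed points of $\R\P^m$.
\item Suppose $m$ is odd. Let $\OGW_{d,n}$ be the invariant of $(\C\P^m,\R\P^m)$ defined in \cite{ST1}, in degree $d$, with $n$ boundary constraints and no interior constraints. Then
\[
\OGW_{d,n}=\pm2S_{m,d},\qquad R_{m,d}\equiv G_{m,d}\pmod2 .
\]
\end{enumerate}
\end{theorem}

Thus, for $m$ odd, we may subtract a fixed number of hyperbolic planes from $N_{m,d}(A)$ and obtain a class of rank $G_{m,d}$. It refines both the Gromov--Witten invariant and the open invariant. It also follows that $\OGW_{d,n}$ is an even integer and that $\OGW_{d,n}\equiv2G_{m,d}\pmod 4$. The recursions of \cite{ST2} now compute $N_{m,d}(k^n)$ for odd $m$, up to a factor $\la\pm1\ra$. For example, in $\P^5$ the Witt classes in degrees $5$, $9$ and $13$ are $\pm\la1\ra$, $\pm987\la1\ra$ and $\pm21390705\la1\ra$. The dependence on $A$ is described in Corollary~\ref{cor:serre}.

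The theory for surfaces has developed quickly. In particular, Brugall\'e, Rau and Wickelgren \cite{BRW} express the invariants of rational del Pezzo surfaces of degree at least $6$ through Welschinger numbers. We know of no earlier quadratic count of rational curves of unbounded degree through points in dimension four or more.

Our correction terms are modeled on symplectic constructions. Bounding chains are due to Fukaya, Oh, Ohta and Ono \cite{FOOO}, and Welschinger \cite{Wel3} corrected disk counts by linking numbers. The closest model is Chen's geometric version \cite{Chen} of \cite{ST1}, which develops a suggestion of Georgieva. It assumes that the Lagrangian is an odd-dimensional homology sphere over the coefficient ring, so for $\R\P^m$ it requires $m$ odd and $2$ inverted. Inverting $2$ would kill all torsion in the Witt ring. In our construction, a cone with vertex $o_\sigma$ takes the place of a bounding chain. Witt valued linking numbers and writhes were studied in \cite{LR} and \cite{AK}.

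We treat only projective spaces. The comparison with \cite{ST1} is proved only when all the points are real. For $m=2$ we do not compare our indices with those of \cite{KLSWb}.

The proof of Theorem~\ref{thm:main} has the following steps. For each tree $T$, the bridged curves of type $T$ form a smooth proper stack $Z_T$ over $\Z$, with an evaluation map to $Y=(\P^m)^{[n]\sqcup\Sigma}$. We find a divisor $B_T$ for which $\omega_{Z_T/Y}(B_T)$ is a square. Some components of $B_T$ are contracted by the evaluation map. The others come in pairs: the divisor in $Z_T$ where the two ends of a bridge $e$ coincide is birational to a divisor of nodal curves in $Z_{T/e}$. The central result, stated precisely as Theorem~\ref{thm:orient}, is the following.

\begin{theorem}\label{thm:introorient}
There are square roots of the line bundles $\omega_{Z_T/Y}(B_T)$, defined over $\Z$ and equivariant for $\mfS_n$, whose residues along paired divisors are opposite.
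\end{theorem}

Informally, the normal crossings union of the $Z_T$ is oriented over $Y$. The signs in Theorem~\ref{thm:introorient} are fixed by a rigidity argument, which works because all strata have torsion-free Picard group and only the units $\pm1$. The theorem implies that the generic count is an unramified Witt class on a rational variety, and hence constant.

\section{Rational curves in projective space}

\subsection{Definitions of moduli spaces}
Write $P=\P^m_\Z$. Let $F$ be a nonempty finite set and $a\ge0$, with $a>0$ or $|F|\ge3$. Let $M(F,a)$ be the stack of genus $0$ stable maps to $P$ of degree $a$ with points marked by $F$. It is proper over $\Z$, with finite diagonal and projective coarse space \cite{AO}. We use the following standard facts; compare \cite{FP}.

Since $H^1(C,f^*T_P)=0$ for every stable map $f:C\to P$, the stack $M(F,a)$ is smooth over the stack of prestable curves. It is therefore smooth over $\Z$, of relative dimension $(m+1)a+m-3+|F|$, and its geometric fibers are irreducible. Its boundary is a relative normal crossings divisor whose local branches correspond to the nodes of $C$. The boundary divisors $\delta$ correspond to the stable decompositions $(F_1,a_1\,|\,F_2,a_2)$. If $F_1$ and $F_2$ are nonempty, then gluing identifies $\delta$ with $M(F_1\sqcup\{x\},a_1)\times_PM(F_2\sqcup\{x'\},a_2)$.

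\begin{lemma}\label{lem:aut}
In every characteristic, a general point of $M(F,a)$ has trivial automorphism group scheme. In characteristic $0$, the points with automorphisms have codimension at least $2$.
\end{lemma}

\begin{proof}
A general map $\P^1\to\P^m$ of positive degree is birational onto its image. This proves the first claim. It also shows that a general point of a boundary divisor has no automorphisms, since a marked point prevents the two components from being exchanged. The maps from $\P^1$ that factor through a cover of degree $b\ge2$ have codimension at least $(b-1)\bigl((m+1)a/b-2\bigr)$. This is at least $2$ unless $m=a=b=2$. In that case a general marked point is not fixed by the covering involution.
\end{proof}

Let $\Lambda$ be the scheme of tuples $(\ell;x,x',o)$, where $\ell$ is a line in $P$ and $x,x',o\in\ell$. It is the threefold fiber product of the universal line over the Grassmannian and has relative dimension $2m+1$. Let $\theta$ be the Pl\"ucker class, and let $H_x,H_{x'},H_o$ be the pullbacks of the hyperplane class. Then
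\begin{equation}\label{eq:Lambda}
K_\Lambda=(2-m)\theta-2(H_x+H_{x'}+H_o),\qquad [\{x=x'\}]=H_x+H_{x'}-\theta,
\end{equation}
and similarly for the divisors $\{x=o\}$ and $\{x'=o\}$.

\subsection{Picard groups}
A \emph{tower} is a stack obtained from $P$ by finitely many steps $X\mapsto X\times_PV$. Here $X\to P$ is any morphism, and $V\to P$ is one of
\[
\ev_i:M(F,a)\to P,\qquad x:\Lambda\to P,\qquad \mathrm{pr}_1:P\times P\to P .
\]
These three maps are $\mathrm{GL}_{m+1}$-equivariant. So they are Zariski locally trivial, compatibly with all invariant divisors.

\begin{lemma}\label{lem:tower}
A tower $X$ is smooth and proper over $\Z$, has irreducible geometric fibers, and satisfies the conclusions of Lemma~\ref{lem:aut}. Its units are $\pm1$. The group $\Pic X$ injects into $\Pic X_{\bar\Q}$, which is torsion-free.
\end{lemma}

\begin{proof}
The first two sentences follow from local triviality. The map $\Pic X\to\Pic X_\Q$ is injective because vertical divisors are principal. The map $\Pic X_\Q\to\Pic X_{\bar\Q}$ is injective by properness.

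Now work over an algebraically closed field of characteristic $0$. In a step $X\times_PV\to X$, a line bundle that is trivial on the geometric generic fiber is a pullback, and pullback is injective. So it suffices to show that a fiber $\Phi$ of $V\to P$ has torsion-free Picard group. This is clear for $\Lambda$ and for $P\times P$.

Let $V=M(F,a)$. Pullback to the universal curve is injective on Picard groups, so we may add marks and assume $|F|\ge3$. Put the $i$th mark at $\infty$, with image $[1:0:\dots:0]$, and put two other marks at $0$ and $1$. The complement of the boundary in $\Phi$ is then $M_{0,F}\times\Omega$. Here $\Omega$ consists of the tuples of polynomials $(f_0,\dots,f_m)$ without common zero, with $f_0$ monic of degree $a$ and the others of degree less than $a$. It is the complement in an affine space of a subset of codimension at least $m\ge2$. Hence $M_{0,F}\times\Omega$ has trivial Picard group, and its units come from $M_{0,F}$.

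A torsion class on $\Phi$ is thus represented by a combination $D$ of boundary divisors with $rD=\Div(g)$, where $r>0$ and $g$ is a unit on $M_{0,F}$. The pullback to $\Phi$ of each boundary divisor of $\bar M_{0,F}$ has a component of multiplicity one that dominates it. So the divisor of $g$ on $\bar M_{0,F}$ is divisible by $r$. Since $\Pic\bar M_{0,F}$ is torsion-free \cite{Keel}, the function $g$ is an $r$th power, and $D$ is principal.
\end{proof}

\subsection{The canonical class modulo two}\label{sec:K}
Put $\epsilon=1$ if $m$ is even and $\epsilon=0$ if $m$ is odd. Suppose each $i\in F$ is given a \emph{charge} $q_i$, where $q_i=1$ if $m$ is odd and $q_i\in\{1,2\}$ if $m$ is even. The \emph{weight} is
\[
\nu=\epsilon a+\sum_{i\in F}q_i .
\]
The charges are \emph{admissible} if $\nu$ is even for $m$ odd, or $\nu\equiv3\pmod4$ for $m$ even. The two sides of a boundary divisor $\delta$ have weights $\nu_j=\epsilon a_j+\sum_{F_j}q_i$, with $\nu_1+\nu_2=\nu$. For admissible charges, call $\delta$ \emph{odd} if $\nu_1\nu_2/2^\epsilon$ is odd. For $m$ odd this means that $\nu_1$ is odd. For $m$ even it means that $\nu_1\equiv1,2\pmod4$. Let $B(F,a)$ be the sum of the odd boundary divisors, and put $H_i=\ev_i^*\sO(1)$.

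The next proof uses divisor relations of the kind found in \cite{Pan} and \cite{dJS}.

\begin{proposition}\label{prop:K}
For admissible charges,
\[
K_{M(F,a)}+\epsilon\sum_iq_iH_i+B(F,a)\in2\Pic M(F,a).
\]
If all charges are $1$, the square root can be linearized for the permutations of $F$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tower}, an identity between integral classes may be checked over $\bar\Q$ with rational coefficients. Let $\pi$ be the universal curve, with relative dualizing sheaf $\omega$, sections $s_i$ and universal map $f$. Put $\psi_i=s_i^*\omega$ and $\lambda(\sN)=\det R\pi_*\sN$, and let $\la\ ,\ \ra$ be the Deligne pairing. In genus $0$, Riemann--Roch gives $2\lambda(\sN)=\la\sN,\sN-\omega\ra$.

Suppose $\sN_0$ has degree $0$ on fibers and degrees $\pm b_\delta$ on the two components over a general point of $\delta$. Outside codimension two, $\sN_0$ differs from a pullback by $\sum b_\delta C_\delta$, where $C_\delta$ is one of the two components over $\delta$. Since $\la C_\delta,C_\delta\ra=-\delta$, we have $\la\sN_0,\sN_0\ra=-\sum b_\delta^2\,\delta$. Taking $\sN_0=\omega(2s_i)$ gives $\la\omega,\omega\ra=-\sum\delta$.

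Now let $\sN=f^*\sO(\epsilon)(\sum q_is_i)$, which has degree $\nu$. Taking $\sN_0=2\sN+\nu\omega$ gives $\la\sN,\sN\ra+\nu\la\sN,\omega\ra=\sum\nu_1\nu_2\,\delta$. Therefore
\begin{equation}\label{eq:lambda}
2\lambda(\sN)=-(\nu+1)\la\sN,\omega\ra+\sum_\delta\nu_1\nu_2\,\delta .
\end{equation}
If $m$ is even, then $4$ divides $\nu+1$, so $\lambda(\sN)\equiv B(F,a)\pmod2$. If $m$ is odd, then $\lambda(\sN)=-\sum\psi_i=-\la\sN,\omega\ra$, and \eqref{eq:lambda} becomes $(1-\nu)\lambda(\sN)=\sum\nu_1\nu_2\,\delta$. Since $\nu$ is even, we get the same congruence.

The canonical class of the stack of prestable curves is
\[
\lambda\bigl(\Omega_\pi\otimes\omega({\textstyle\sum}s_i)\bigr)=\lambda\bigl(\omega^2({\textstyle\sum}s_i)\bigr)-\sum\delta=\sum\psi_i-2\sum\delta .
\]
The relative tangent bundle of $M(F,a)$ over this stack is $\pi_*f^*T_P$. The Euler sequence and restriction to the sections give
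\begin{align*}
K_{M(F,a)}&=-(m+1)\lambda(f^*\sO(1))+\sum\psi_i-2\sum\delta,\\
\lambda(\sN)&=\epsilon\lambda(f^*\sO(1))+\sum\Bigl(\epsilon q_iH_i-\tbinom{q_i+1}2\psi_i\Bigr).
\end{align*}
The binomial coefficients are $1$ or $3$. Hence $K_{M(F,a)}+\epsilon\sum q_iH_i\equiv\lambda(\sN)\pmod 2$, which proves the first claim.

If all charges are $1$, the computation writes the square root as an integral combination of $\lambda(f^*\sO(1))$, $\sum H_i$, $\sum\psi_i$, $\la\sN,\omega\ra$ and invariant sums of boundary divisors. Each of these has a natural linearization.
\end{proof}

The charges $q_i=1$ on $M([n],d)$ are admissible. For $m$ odd this is part of Hypothesis~\ref{hyp}. For $m$ even, the equation $(m+1)(d-1)=(m-1)(n-2)$ gives $d=1+(m-1)j$ and $n=2+(m+1)j$ for some integer $j$. So $n+d=3+2mj\equiv3\pmod4$.

\section{Bridged curves}

\subsection{The moduli stacks}
By a \emph{tree} we mean a finite tree $T$ with degrees $d_v\ge0$ of sum $d$ and a distribution of the marks $[n]$ among the vertices, subject to two conditions. Write $F_v$ for the set of marks and ends of edges at $v$. First, $d_v>0$ or $|F_v|\ge3$ for every $v$. Second, cutting any edge divides the marks and the degree according to an odd splitting.

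Distinct edges give distinct splittings. Otherwise the part of $T$ between them would have degree $0$ and no marks, contrary to the first condition. So we regard the edge set $E(T)$ as a subset of $\Sigma$. Every leaf carries a mark, so $T$ has no automorphisms. Contracting a set $E'$ of edges gives a tree $T/E'$. The tree with one vertex is denoted by $\bullet$.

\begin{definition}\label{def:Z}
The stack $Z_T$ of \emph{bridged curves of type $T$} parametrizes the following data:
\begin{enumerate}
\item a stable map $f_v\in M(F_v,d_v)$ for each vertex $v$;
\item a point $o_\sigma\in P$ for each $\sigma\in\Sigma$;
\item for each edge $e$, a line $\ell_e$ containing $o_e$ and the images of the two ends of $e$.
\end{enumerate}
Put $Z=\coprod_TZ_T$ and $Y=P^{[n]\sqcup\Sigma}$. The map $\ev:Z\to Y$ records the images of the marks and the points $o_\sigma$. It is equivariant for $\mfS_n$.
\end{definition}

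In particular $Z_\bullet=M([n],d)\times P^\Sigma$. Adding the vertices and edges one at a time, starting from the mark $1$, shows that $Z_T$ is a tower. Its relative dimension is
\[
\sum_v\bigl((m+1)d_v+m-3+|F_v|\bigr)+|E(T)|+m\bigl(|\Sigma|-|E(T)|\bigr)=m(n+|\Sigma|),
\]
which is that of $Y$.

For an edge $e$, let $D_e\subset Z_T$ be the divisor where the two ends of $e$ have the same image. For an end $x$ of $e$, let $D_x$ be the divisor where $x$ maps to $o_e$. By local triviality in the tower, these divisors are smooth and irreducible, and the $D_e$ together with the boundary divisors of the $M(F_v,d_v)$ have normal crossings.

\subsection{The divisor $B$}
Give each mark the charge $1$. Let $x\in F_v$ be an end of an edge $e$, and let $(I,a)$ be the side of $e$ that does not contain $v$. Define the charge $q_x$ by
\[
q_x\equiv|I|+\epsilon a\pmod{2^{1+\epsilon}} .
\]
For $m$ odd both ends of an edge have charge $1$. For $m$ even one end has charge $1$ and the other has charge $2$.

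The weight of each vertex is congruent to $n+\epsilon d$ modulo $2^{1+\epsilon}$, so its charges are admissible. Similarly, a node of $f_v$ divides the marks and the degree of the whole tree into two parts, and whether the node is odd depends only on this division. In particular, it is unchanged when edges are contracted.

Define
\[
B_T=\sum_vB(F_v,d_v)+\sum_{e\in E(T)}D_e+\sum_{\text{ends }x,\ q_x=1}D_x,\qquad B=\coprod_TB_T .
\]

\begin{proposition}\label{prop:square}
The line bundle $\omega_{Z_T/Y}(B_T)$ is a square.
\end{proposition}

\begin{proof}
Write $x,x'$ for the ends of an edge. The description as a fiber product gives
\[
\omega_{Z_T/Y}=\sum_vK_{M(F_v,d_v)}+(m+1)\sum_{i\in[n]}H_i+\sum_e\bigl(K_\Lambda+(m+1)(H_x+H_{x'}+H_o)\bigr).
\]
By Proposition~\ref{prop:K} and \eqref{eq:Lambda}, this is congruent modulo $2$ to
\[
\sum_vB(F_v,d_v)+\sum_e\Bigl(m\theta+\epsilon\bigl((q_x+1)H_x+(q_{x'}+1)H_{x'}+H_o\bigr)\Bigr).
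\]
If $m$ is odd, the term of $e$ is $\theta\equiv D_e+D_x+D_{x'}$. If $m$ is even and $q_x=1$, it is $H_{x'}+H_o\equiv D_e+D_x$.
\end{proof}

For $e\in E(T)$, let $\delta_e\subset Z_{T/e}$ be the boundary divisor on which the vertex obtained by contracting $e$ splits as it does in $T$. Call a divisor \emph{contracted} if its image in $Y$ has smaller dimension.

\begin{lemma}\label{lem:components}
In characteristic $0$, the geometric components of $B$ are the divisors $D_e\subset Z_T$ and $\delta_e\subset Z_{T/e}$, each occurring once as $(T,e)$ varies, together with some contracted divisors.
\end{lemma}

\begin{proof}
An odd boundary divisor at a vertex with $F_1$ and $F_2$ nonempty determines a tree with one more edge. These divisors are exactly the $\delta_e$. If $F_1=\emptyset$, the unmarked component can be moved while its point of attachment stays fixed. It moves in a family of dimension $(m+1)a_1-2>0$, so the divisor is contracted.

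It remains to consider $D_x$ with $q_x=1$. Let $x'\in F_w$ be the other end of the edge $e$. We claim that $d_w>0$ or $|F_w|\ge4$. For $m$ odd this holds because $|F_w|$ is even. For $m$ even we have $q_{x'}=2$, whereas three charges have sum $3$ modulo $4$ only if all are $1$. So forgetting $x'$ is a morphism on $M(F_w,d_w)$ with one-dimensional fibers. At a general point of $D_x$ we may move $x'$ in this fiber, taking for $\ell_e$ the line through $o_e$ and $f_w(x')$. This does not change the image in $Y$.
\end{proof}

\subsection{Common strata}
Let $E'\subset E(T)$. Modify Definition~\ref{def:Z} as follows: for $e\in E'$, omit the line and require the two ends of $e$ to have the same image. The result is a tower, and gluing identifies it with $\bigcap_{e\in E'}\delta_e\subset Z_{T/E'}$. Let $C(T,E')$ be the open substack where this common image differs from $o_e$ for every $e\in E'$. Its complement has codimension $m\ge2$. So Lemma~\ref{lem:tower} gives
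\begin{equation}\label{eq:rigid}
\Pic C(T,E')\text{ is torsion-free},\qquad \sO(C(T,E'))^\times=\{\pm1\}.
\end{equation}

On $C(T,E')$ each omitted line can be restored in exactly one way. Thus $C(T,E')$ is also open in $\bigcap_{e\in E'}D_e\subset Z_T$. Both embeddings commute with $\ev$.

The divisors $B_T-\sum_{E'}D_e$ and $B_{T/E'}-\sum_{E'}\delta_e$ have the same restriction $B'$ to $C(T,E')$. Indeed, the $D_x$ for ends of edges in $E'$ do not meet $C(T,E')$. The remaining branches on both sides come from the edges outside $E'$ and from the odd nodes of the $f_v$.

Choose an order of $E'$. Iterated Poincar\'e residues then identify the restrictions of both $\omega_{Z_T/Y}(B_T)$ and $\omega_{Z_{T/E'}/Y}(B_{T/E'})$ with $\omega_{C(T,E')/Y}(B')$. We obtain an isomorphism
\[
\rho_{T,E'}:\omega_{Z_T/Y}(B_T)|_{C(T,E')}\longrightarrow\omega_{Z_{T/E'}/Y}(B_{T/E'})|_{C(T,E')} .
\]
A change of order changes both residues by the same sign. So $\rho_{T,E'}$ is independent of the order, and these isomorphisms are compatible with $\mfS_n$. For the same reason, if $e\in E=E(T)$, then
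\begin{equation}\label{eq:trans}
\rho_{T,E}=\rho_{T/e,\,E\setminus e}\circ\rho_{T,e}\qquad\text{on }C(T,E).
\end{equation}

\section{Orienting the evaluation map}

\begin{theorem}\label{thm:orient}
There are line bundles $\sL_T$ on $Z_T$ and isomorphisms
\[
\varphi_T:\sL_T^{\otimes2}\to\omega_{Z_T/Y}(B_T),\qquad \gamma_{T,e}:\sL_T|_{C(T,e)}\to\sL_{T/e}|_{C(T,e)}
\]
such that
\begin{equation}\label{eq:opposite}
\varphi_{T/e}\circ\gamma_{T,e}^{\otimes2}=-\rho_{T,e}\circ\varphi_T .
\end{equation}
The line bundle $\sL=(\sL_T)$ on $Z$ has an $\mfS_n$-linearization for which $\varphi=(\varphi_T)$ and the collection $(\gamma_{T,e})$ are equivariant.
\end{theorem}

\begin{proof}
\emph{Step 1: the tree with one vertex.} By Proposition~\ref{prop:K}, there is a linearized line bundle $\sL_\bullet$ on $M=M([n],d)$ with an isomorphism $\varphi_\bullet:\sL_\bullet^{\otimes2}\to\omega_{M/P^n}(B([n],d))$. This isomorphism is unique up to sign, so $\mfS_n$ acts on it through a character. We show that the character is trivial on the transposition $\tau=(12)$.

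Let $\delta$ be the boundary divisor with $(F_1,a_1)=(\{1,2\},0)$, and let $z$ be a general point of $\delta$ in characteristic $0$. The involution $\tau$ fixes $\delta$ pointwise and acts by $-1$ on its normal line. So it acts by $-1$ on $\det T_zM$. It acts by $(-1)^m$ on $\det T_{\ev(z)}P^n$. The divisor $\delta$ has $\nu_1=2$, so it is odd exactly when $m$ is even. Hence $\tau$ acts by $(-1)^{m+1}$ on the fiber of $\sO(B([n],d))$ at $z$. The product of these three signs is $1$. The action on the fiber of $\sL_\bullet^{\otimes2}$ is also trivial, being the square of a sign. Thus $\varphi_\bullet$ is equivariant. We pull it back to $Z_\bullet$.

\emph{Step 2: normalization on the deepest stratum.} Let $E=E(T)$ be nonempty and put $C=C(T,E)$. Consider triples $(\sL_T,\varphi_T,\gamma_T)$, where $\sL_T$ and $\varphi_T$ are as in the statement and $\gamma_T:\sL_T|_C\to\sL_\bullet|_C$ is an isomorphism with
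\begin{equation}\label{eq:normal}
\varphi_\bullet\circ\gamma_T^{\otimes2}=(-1)^{|E|}\rho_{T,E}\circ\varphi_T .
\end{equation}
We claim that such a triple exists and is unique up to unique isomorphism.

Proposition~\ref{prop:square} provides $\sL_T$ and $\varphi_T$. The bundles $\sL_T|_C$ and $\sL_\bullet|_C$ have isomorphic squares. By \eqref{eq:rigid} there is an isomorphism $\gamma_T$ between them, and \eqref{eq:normal} holds up to sign. We correct the sign by replacing $\varphi_T$ with $-\varphi_T$ if necessary.

Let $(\sL_T',\varphi_T',\gamma_T')$ be another triple. By Lemma~\ref{lem:tower}, there are exactly two isomorphisms $\sL_T\to\sL_T'$, and they differ by a sign. Exactly one of them carries $\gamma_T$ to $\gamma_T'$. It carries $\varphi_T$ to $\pm\varphi_T'$, and the sign is $+$ by \eqref{eq:normal}. This proves the claim.

The conditions on a triple are compatible with $\mfS_n$. So each $g\in\mfS_n$ gives a unique isomorphism from the pullback of the triple of $gT$ to the triple of $T$. By uniqueness these isomorphisms satisfy the cocycle condition. They define the linearization of $\sL$.

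\emph{Step 3: a single edge.} Put $\gamma_\bullet=\mathrm{id}$. By \eqref{eq:rigid}, there are exactly two isomorphisms $\sL_T|_{C(T,e)}\to\sL_{T/e}|_{C(T,e)}$. Let $\gamma_{T,e}$ be the one that restricts to $\gamma_{T/e}^{-1}\circ\gamma_T$ on $C(T,E)$. This choice is equivariant. The two sides of \eqref{eq:opposite} differ by a constant sign. They agree on $C(T,E)$ by \eqref{eq:trans} and by \eqref{eq:normal} for $T$ and $T/e$.
\end{proof}

The only choices were the linearization of $\sL_\bullet$ and the sign of $\varphi_\bullet$. We fix them for the rest of the paper.

\section{The degree of the twisted evaluation map}\label{sec:twist}

Let $U\subset Y$ be the complement of the images of three closed subsets of $Z$: the divisor $B$, the locus with nontrivial automorphisms, and the locus of points not isolated in their fibers. The set $U$ is open and stable under $\mfS_n$. It is dense in every fiber of $Y\to\operatorname{Spec}\Z$, by Lemma~\ref{lem:tower} and the equality $\dim Z_T=\dim Y$.

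Over $U$ the map $\ev$ is a finite morphism of regular schemes of equal dimension, so it is flat. Duality gives a trace $\operatorname{tr}:\ev_*\omega_{Z/Y}\to\sO_U$ and a nondegenerate symmetric form
\[
Q(u,u')=\operatorname{tr}\bigl(\varphi(u\otimes u')\bigr)\qquad\text{on }\ev_*\sL|_U .
\]
This is the usual construction of the degree of an oriented map; see \cite{KLSWb,BW}.

A finite \'etale algebra $A$ of degree $n$ over any ring determines an $\mfS_n$-torsor. Twisting by it gives $Z_A\to Y_A\supset U_A$ and a form $Q$ on $U_A$, compatibly with base change. For a point $y\in U_A(K)$ over a field, the form $Q_y$ is an orthogonal sum over the points $z$ of the fiber. The class of the summand of $z$ is $\operatorname{ind}(z)\in\GW(K)$. If $\ev$ is \'etale at $z$, write $\det d(\ev)=J_z\,\varphi(u\otimes u)$ for a generator $u$ of $\sL$ at $z$. Then $\operatorname{ind}(z)=\Tr_{k(z)/K}\la J_z\ra$.

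An element of $\GW(K)$ is determined by its rank and its image in the Witt ring $\W(K)$. The rank of $Q$ is a constant $R_{m,d}$, so it suffices to prove Theorem~\ref{thm:main} in Witt rings. The variety $Y_A$ contains an affine space as a dense open subset, namely the product of the Weil restrictions of $\mathbb A^m$. In particular $\W(k)\to\W(k(Y_A))$ is injective, which gives the uniqueness in Theorem~\ref{thm:main}.

We recall what we need about the Rost--Schmid complex; see \cite[\S2]{Fas} and \cite[Proposition 6.6]{Feld}. Let $k$ have characteristic $0$. For a scheme $X$ of finite type over $Y_A$, put
\[
C_i(X)=\bigoplus_{x\in X,\ \dim x=i}\W\bigl(k(x),\ \det\Omega_{k(x)/k}\otimes\omega_{Y_A}^{-1}\bigr).
\]
There are differentials $\partial:C_i(X)\to C_{i-1}(X)$. At a regular point of codimension one, $\partial$ is the second residue map. A proper morphism $f$ induces a map $f_*$ that commutes with $\partial$. On the summand of $x$, the map $f_*$ is the trace if $k(x)$ is finite over $k(f(x))$, and is zero otherwise.

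\begin{proof}[Proof of Theorem~\ref{thm:main} in characteristic $0$]
Let $X$ be the coarse space of $Z_A$. It is projective, and by Lemma~\ref{lem:tower} it agrees with $Z_A$ outside codimension two. Let $u$ be a rational section of $\sL$ that is nonzero on each component, and put $\eta=\varphi(u\otimes u)$. The class $\la\eta\ra\in C_{\dim X}(X)$ does not depend on $u$.

Let $w\in X$ have codimension one, and choose $u$ to generate $\sL$ at $w$. If $w\notin B$, then $\eta$ generates $\omega_{Z/Y}$ at $w$, so $\partial_w\la\eta\ra=0$. If $w\in B$, then $\eta$ has a simple pole, and $\partial_w\la\eta\ra=\la\res_w\eta\ra$ is the class of its Poincar\'e residue. Sign conventions can change this formula only by a sign common to all $w$.

Consider the twist of $\coprod_{(T,e)}C(T,e)$. Its two embeddings in $Z_A$ send each of its generic points to a pair $w',w''$ of generic points of $B$. These have the same residue field and the same map to $Y_A$. The isomorphisms $\gamma_{T,e}$ descend to the twist, so \eqref{eq:opposite} gives
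\[
\la\res_{w''}\eta\ra=\la-\res_{w'}\eta\ra=-\la\res_{w'}\eta\ra .
\]
Hence the contributions of $w'$ and $w''$ to $\ev_*\partial\la\eta\ra$ cancel. By Lemma~\ref{lem:components}, all other components of $B$ are contracted and contribute zero. Therefore $\partial\,\ev_*\la\eta\ra=0$. Note that this argument includes the $Z_T$ that do not dominate $Y$.

The class $\ev_*\la\eta\ra\in\W(k(Y_A))$ is that of the generic fiber of $Q$. We have shown that it has no residues on an affine space over $k$. By Milnor's exact sequence for the Witt group of a rational function field \cite[IX.3]{Lam} and induction on the dimension, it comes from a class $N_{m,d}(A)\in\W(k)$.

Finally, let $y\in U_A(K)$. After base change we may assume $K=k$. The class $Q-N_{m,d}(A)$ over the regular local ring $\sO_y$ vanishes over its fraction field. Let $t_1,\dots,t_r$ be regular parameters. The Witt ring of the discrete valuation ring $(\sO_y)_{(t_1)}$ injects into that of its fraction field, so the class vanishes over $\Frac(\sO_y/t_1)$. Repeating with $t_2,\dots,t_r$ gives $Q_y=N_{m,d}(A)$.
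\end{proof}

\section{Positive characteristic}\label{sec:p}

For a discrete valuation ring $O$ with uniformizer $p$ and residue field $k$, the sequence
\begin{equation}\label{eq:MH}
0\to\W(O)\to\W(\Frac O)\xrightarrow{\ \partial_p\ }\W(k)
\end{equation}
is exact, also in residue characteristic $2$. Moreover, a class in $\W(\Q)$ with $\partial_p=0$ for all $p$ is a multiple of $\la1\ra$. See \cite[Chapter IV, \S\S2--3]{MH}.

\begin{proof}[Proof of Theorem~\ref{thm:main} in characteristic $p$]
Choose a complete discrete valuation ring $O$ of characteristic $0$ with uniformizer $p$ and residue field $k$. Lift $A$ to a finite \'etale $O$-algebra $\tilde A$. Let $\tilde N\in\W(\Frac O)$ be the invariant of $\tilde A\otimes\Frac O$.

Given $K/k$, choose a complete discrete valuation ring $O'\supset O$ with uniformizer $p$ and residue field $K$ \cite[Theorem 29.1]{Mat}. By smoothness, any $y\in U_A(K)$ lifts to $\tilde y\in U_{\tilde A}(O')$. The form $Q_{\tilde y}$ is nondegenerate over $O'$, and its class over $\Frac O'$ is that of $\tilde N$. So $\partial_p\tilde N$ vanishes in $\W(K)$.

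Taking $K=k(Y_A)$ shows that $\partial_p\tilde N=0$, and hence $\tilde N\in\W(O)$. Let $N_{m,d}(A)$ be its reduction. For arbitrary $K$ and $y$, the injectivity in \eqref{eq:MH} gives $Q_{\tilde y}=\tilde N$ in $\W(O')$. Reducing modulo $p$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}(1)]
The preceding proof, with $O=\Z_p$, shows that $\partial_pN_{m,d}(\Q^n)=0$ for every prime $p$. So the Witt class of $N_{m,d}(\Q^n)$ is $S_{m,d}\la1\ra$. By reduction and base change, the same holds over every field. Together with the rank, this gives the formula.
\end{proof}

This use of $\W(\Z)$ follows \cite{BW}. The next corollary follows the argument given for surfaces in \cite{BRW}. Let $t_A$ be the trace form of $A$.

\begin{corollary}\label{cor:serre}
There are classes $c_i\in\W(\Z[1/2])$, depending only on $m$ and $d$, such that
\[
N_{m,d}(A)=\sum_{i\le n/2}c_i\,{\textstyle\bigwedge^i}t_A\qquad\text{in }\W(k)
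\]
for all $k$ of characteristic not $2$ and all $A$. If $2$ is a square in $k$, then $N_{m,d}(A)$ is determined by $t_A$, by $R_{m,d}$, and by the signatures of the real counts $N_{m,d}(\R^{n-2l}\times\C^l)$.
\end{corollary}

\begin{proof}
Over a field of characteristic not $2$, the $\bigwedge^it_A$ with $i\le n/2$ form a basis of the Witt invariants of \'etale algebras \cite[Theorem 29.2]{GMS}. This gives the formula in characteristic $0$, with $c_i\in\W(\Q)$. Let $p$ be odd. Applying $\partial_p$ to the formula for $\tilde A$ shows that $\sum\partial_p(c_i)\bigwedge^it_A=0$ for all $A$ in characteristic $p$. Hence $\partial_pc_i=0$, and the formula holds in characteristic $p$ by reduction.

The kernel of the signature on $\W(\Z[1/2])$ is generated by $\la1\ra-\la2\ra$. For $A=\R^{n-2l}\times\C^l$, the signature of $\bigwedge^it_A$ is the coefficient of $u^i$ in $(1+u)^{n-l}(1-u)^l$. This is a polynomial of degree $i$ in $l$. So the real counts determine the signatures of the $c_i$.
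\end{proof}

\section{Rank and signature}

\subsection{The rank}
Let $R_T$ be the degree of $Z_T\to Y$, so that $R_{m,d}=\sum_TR_T$ and $R_\bullet=G_{m,d}$. For a side $\alpha=(I,a)$, put
\[
c(\alpha)=(m+1)a+m-2-(m-1)|I| .
\]
The two sides $\alpha,\alpha'$ of a splitting satisfy $c(\alpha)+c(\alpha')=m-1$.

Let $\alpha$ be a side of an edge $e$ of $T$, and let $x$ be the end of $e$ on that side. Cutting at $x$ gives decompositions
\begin{equation}\label{eq:cut}
Z_T=X_\alpha\times_PX',\qquad Y=Y_\alpha\times Y' .
\end{equation}
Here $X_\alpha$ parametrizes the stable maps and bridges on the side $\alpha$, and $Y_\alpha$ records their marks and auxiliary points. The stack $X'$ parametrizes the remaining data, including the point of $\Lambda$ that belongs to $e$. The dimension count after Definition~\ref{def:Z} gives $\dim X_\alpha-\dim Y_\alpha=c(\alpha)$.

\begin{lemma}\label{lem:rank}
If $R_T\ne0$, then $0\le c(\alpha)\le m-1$ for both sides of every edge. For trees that satisfy these inequalities,
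\[
R_T=\prod_v\int_{M(F_v,d_v)_\C}\ \prod_{i\in F_v}H_i^{\,h_i},
\]
where $h_i=m$ for a mark, and $h_x=c(\alpha)$ for an end $x$ lying on the side $\alpha$ of its edge. Moreover:
\begin{enumerate}
\item If $m\le3$, then $R_T=0$ for all $T\ne\bullet$.
\item If $m$ is odd, then $R_{m,d}\equiv G_{m,d}\pmod2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $R_T\neq0$, then $X_\alpha$ dominates $Y_\alpha$ for each side $\alpha$, which gives the inequalities. The pairs of points collinear with a fixed point have class $\sum_{i+j=m-1}H_x^iH_{x'}^j$ in $P\times P$. By dimension, only the term with $i=c(\alpha)$ contributes to the degree. This gives the formula.

For $m=2$ we have $|I|+a\equiv-c(\alpha)\pmod4$, so a splitting with $c(\alpha)\in\{0,1\}$ is not odd. For $m=3$ the inequalities force $c(\alpha)=1$ and $|I|=2a$. This proves (1).

For (2), the $2$-group generated by $(12),(34),\dots,(n-1\ n)$ permutes the trees and preserves $R_T$. It suffices to show that a fixed tree $T\ne\bullet$ has $R_T=0$. Let $(I,a)$ be a side of an edge. Since $|I|$ is odd, some generator $\tau=(ij)$ has $i\in I$ and $j\notin I$. Both $I$ and $\tau I$ are cut off by edges of $T$. So one of the four sets
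\[
I\cap\tau I=I\setminus\{i\},\qquad \{i\},\qquad \{j\},\qquad [n]\setminus(I\cup\{j\})
\]
is empty. Thus one side $\alpha$ of the edge has a single mark. Its degree $a'$ is positive, so $c(\alpha)=(m+1)a'-1\ge m$ and $R_T=0$.
\end{proof}

\begin{remark}\label{rem:occur}
Let $m\ge5$ and $d\ge2m+1$. The splitting with $|I|=m+4$ and $a=m+1$ is odd, and its sides have $c=3$ and $c=m-4$. Both sides have degree at least $m$, so a general complex curve of either degree has balanced normal bundle \cite{Ran}. After twisting down by the marked points, this bundle is $\sO^{c-1}\oplus\sO(-1)^{m-c}$. Hence the curves on each side pass through general points and sweep out a variety of dimension $c$. So $R_T>0$ for the corresponding tree with one edge.
\end{remark}

\subsection{The signature as an average}
Take $k=\R$ and $A=\R^n$. Let $s_T(y)$ be the signed count of real bridged curves of type $T$ through $y$. For almost all $y$ we have $|s_T(y)|\le R_T$ and $\sum_Ts_T(y)=S_{m,d}$. Let $\mu$ be the product on $Y(\R)$ of the rotation invariant probability measures. Theorem~\ref{thm:values}(2) follows from the next proposition. Its proof is a signed version of Poincar\'e's kinematic formula \cite{How}.

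\begin{proposition}
If $T\ne\bullet$, then $\int_{Y(\R)}s_T\,d\mu=0$.
\end{proposition}

\begin{proof}
We may assume $R_T\ne0$. The two sides of an edge have nonnegative values of $c$ with sum $m-1\ge1$. So there is a side $\alpha$ with $0<c<m$, where $c=c(\alpha)$. We use the decomposition \eqref{eq:cut}. The group $G=\mathrm{SO}(m+1)$ preserves $\mu$ when it acts on $Y_\alpha$ alone. It therefore suffices to show that
\[
\int_Gs_T(gy_\alpha,y')\,dg=0\qquad\text{for almost all }(y_\alpha,y').
\]

The divisor $B_T$ is the sum of pullbacks of a $G$-invariant divisor on $X_\alpha$ and of a divisor on $X'$. Remove these divisors and the points with automorphisms. Let $V$ and $V'$ be the real loci of the resulting fibers over $y_\alpha$ and $y'$. By generic smoothness, they are manifolds of dimensions $c$ and $m-c$. They have maps $\chi,\chi'$ to $\R\P^m$. Put
\[
\Gamma=\{(g,v,v')\in G\times V\times V' : g\chi(v)=\chi'(v')\}.
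\]
This is the transverse pullback of an open subset of $(Z_T\setminus B_T)(\R)$ along $g\mapsto(gy_\alpha,y')$. So $\varphi_T$ and an orientation of $G$ orient $\Gamma$, and the integral to be computed is $\int_\Gamma\mathrm{pr}_G^*dg$. It converges absolutely, because almost all fibers of $\mathrm{pr}_G$ have at most $R_T$ points.

Let $G_0=\mathrm{SO}(m)$ be the identity component of the stabilizer of a base point of $\R\P^m$. Over a small coordinate neighborhood in $V\times V'$, each component of $\Gamma$ is parametrized by
\[
g=\kappa'(v')\,h\,\kappa(v)^{-1},\qquad h\in G_0,
\]
where $\kappa$ and $\kappa'$ are lifts of $\chi$ and $\chi'$ to $G$. Let $\xi(v)\in\bigwedge^c\R^m$ be the image of the coordinate $c$-vector under $\kappa(v)^{-1}d\chi$. Define $\xi'(v')\in\bigwedge^{m-c}\R^m$ in the same way. Reducing $\kappa'^{-1}(dg\,g^{-1})\kappa'$ modulo the Lie algebra of $G_0$ gives $\kappa'^{-1}d\chi'-h\kappa^{-1}d\chi$. Hence, up to a constant factor,
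\[
\mathrm{pr}_G^*dg=\bigl(h\xi(v)\wedge\xi'(v')\bigr)\,dv\,dv'\,dh .
\]
The orientation of $\Gamma$ differs from $dv\,dv'\,dh$ by a constant sign on this connected set. For $0<c<m$ the representation $\bigwedge^c\R^m$ of $G_0$ has no nonzero invariant vector. So the integral over $h$ vanishes, and Fubini's theorem completes the proof.
\end{proof}

\subsection{Open Gromov--Witten invariants}
Let $m$ be odd. Then $L=\R\P^m$ is an orientable, relatively spin Lagrangian in $\C\P^m$ with the real cohomology of a sphere. We recall the definition in \cite[\S1.2]{ST1}, with all interior variables set to zero.

Let $\mathcal M_j(a)$ be the oriented moduli space of stable disks of degree $a\in H_2(\C\P^m,L)=\Z$ with $j$ cyclically ordered boundary points. The forms on $L$, with coefficients in formal variables $s$ and $\mathsf T$, carry operations
\[
\mathfrak m_j(b_1,\dots,b_j)=\delta_{j,1}\,db_1\pm\sum_a\mathsf T^a(\ev_0)_*\bigl(\ev_1^*b_1\wedge\dots\wedge\ev_j^*b_j\bigr),
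\]
defined using $\mathcal M_{j+1}(a)$. The variable $s$ has degree $1-m$. A \emph{bounding chain} is an element $b$ of total degree $1$, without constant term in the formal variables, for which $\sum_j\mathfrak m_j(b^{\otimes j})$ is a multiple of the function $1$. By \cite[Theorems 1 and 2]{ST1}, the superpotential
\[
\sum_j\frac{\pm1}{j+1}\int_L\mathfrak m_j(b^{\otimes j})\wedge b
\]
is the same for all bounding chains with $\int_Lb=s$. Its coefficient of $\mathsf T^ds^n/n!$ is $\OGW_{d,n}$. We will not need the explicit signs.

\begin{proof}[Proof of Theorem~\ref{thm:values}(3)]
The congruence is Lemma~\ref{lem:rank}(2).

Let $\mathrm{vol}$ be the rotation invariant volume form on $L$ of total mass $1$. We claim that $b=s\cdot\mathrm{vol}$ is a bounding chain. The forms $\mathfrak m_j(b^{\otimes j})$ are invariant under $\mathrm{SO}(m+1)$, so they are combinations of $1$ and $\mathrm{vol}$. The terms with $a=0$ vanish, since $db=0$ and $b\wedge b=0$. For $a>0$, the coefficient of $\mathrm{vol}$ is, up to sign, the integral of $\bigwedge_{i=1}^j\ev_i^*b$ over $\mathcal M_{j+1}(a)$. On the locus of irreducible disks, this form is pulled back under the map that forgets the $0$th point. So its integral is zero. This proves the claim, and it follows that
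\[
\OGW_{d,n}=\pm(n-1)!\,\mathcal I,\qquad \mathcal I=\int_{\mathcal M_n(d)}\bigwedge_i\ev_i^*\mathrm{vol}.
\]

Let $M^\circ\subset M([n],d)$ be the locus of maps with smooth domain. Let $\tilde M\to M^\circ(\R)$ be the double cover that chooses one of the two disks bounded by the real locus of the domain. The chosen disk puts the marked points in cyclic order, which divides $\tilde M$ into $(n-1)!$ pieces. By Schwarz reflection, each piece is the locus of irreducible disks in $\mathcal M_n(d)$, and this locus has full measure.

Each piece is connected. Indeed, the space of points on a circle in a given cyclic order is connected, and the real $(m+1)$-tuples of binary forms with a common zero have codimension $m\ge2$. So on each piece the orientation defined by $\varphi_\bullet$ agrees with that of $\mathcal M_n(d)$ up to one sign. The average signed count on a piece is therefore $\pm\mathcal I$.

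The group $\mfS_n$ permutes the pieces transitively. It preserves the measure on $L^n$, and it preserves the signs of curves by Theorem~\ref{thm:orient}. So all pieces have the same average. Theorem~\ref{thm:values}(2) now gives $2S_{m,d}=\pm(n-1)!\,\mathcal I=\pm\OGW_{d,n}$.
\end{proof}

\end{document}
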